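\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{main:all}{Theorem~\ref{thrm:all}}
\newtheorem*{main:spheres}{Theorem~\ref{thrm:spheres}}
\newtheorem*{main:two}{Theorem~\ref{thrm:two}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FP}{FP}

\begin{document}

\title{The BNSR-invariants of the pure braid groups and the curve complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

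\begin{abstract}
We describe the BNSR-invariants $\Sigma^m(P_n)$ of the pure braid groups, for all $m$ and $n$, in terms of the curve complex. A character $\chi$ that kills the center lies in $\Sigma^m(P_n)$ if and only if the curves whose Dehn twists have positive $\chi$-value span an $(m-1)$-acyclic complex. The homotopical and homological invariants agree. Their complement is a finite union of great subspheres, each cut out by Dehn twists and involving a number of strands bounded in terms of $m$. We list these subspheres for $m=2$, and we prove a density conjecture of Ershov and Zaremsky.
\end{abstract}

\maketitle

\section*{Introduction}

The Bieri--Neumann--Strebel--Renz invariants $\Sigma^m(G)$, and their homological counterparts $\Sigma^m(G;\Z)$, are open subsets of the character sphere of a group $G$. They decide which \emph{coabelian} subgroups, meaning those that contain $[G,G]$, are of type $\F_m$ or $\FP_m$. The model for a description in all degrees is the theorem of Meier, Meinert and VanWyk on right-angled Artin groups \cite{MMV98}, which expresses membership through the connectivity of subcomplexes of the defining flag complex. Here we give a description of this kind for the pure braid groups $P_n$, $n\ge3$.

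Koban, McCammond and Meier computed $\Sigma^1(P_n)$ \cite{KMM15}. Zaremsky \cite{Zar17} proved that
\[
\Sigma^0(P_n)\supsetneq\Sigma^1(P_n)\supsetneq\dots\supsetneq\Sigma^{n-2}(P_n)=\Sigma^\infty(P_n),
\]
by studying characters with a single positive coefficient, and posed the problem of a complete computation. The last term is understood, since $\Sigma^{n-2}(P_n/Z(P_n))$ is empty \cite[Example~7.3]{HK24}. For the terms in between, Ershov and Zaremsky \cite{EZ25} conjectured that $\Sigma^{n-3}(P_n/Z(P_n))$ is dense in its sphere. In degree one there are also general descriptions, for K\"ahler groups by Delzant \cite{Del10} and for quasi-projective groups by Liu \cite{Liu26}.

Write a character of $P_n$ as $\chi=\sum_{i<j}\chi_{ij}\omega_{i,j}$, where the $\omega_{i,j}$ are the winding numbers. If $\sum\chi_{ij}\neq0$, then $\chi$ is non-trivial on the center, and $[\chi]\in\Sigma^\infty(P_n)$. Otherwise $\chi$ descends to $P_n/Z(P_n)$, which is the pure mapping class group of a sphere with punctures $\Omega=\{1,\dots,n,\infty\}$. In that case put $\chi_{ji}=\chi_{ij}$, $\chi_{ii}=0$ and $\chi_{i\infty}=\chi_{\infty i}=-\sum_{j\le n}\chi_{ij}$. For $S\subseteq\Omega$ put
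\[
\chi_S=\sum_{\{i,j\}\subseteq S}\chi_{ij}.
\]
This is the value of $\chi$ on the Dehn twist about any curve enclosing exactly the punctures in $S$. Let $\CC_\chi$ be the full subcomplex of the curve complex spanned by the curves for which this value is positive. The \emph{support} of $\chi$ is the set of $i\in\Omega$ with some $\chi_{ij}\ne0$. Our results are as follows.

\begin{main:all}
For all $m\ge1$ we have $\Sigma^m(P_n)=\Sigma^m(P_n;\Z)$. If $\chi\ne0$ kills the center, then $[\chi]\in\Sigma^m(P_n)$ if and only if $\widetilde H_k(\CC_\chi;\Z)=0$ for all $k<m$.
\end{main:all}

\begin{main:spheres}
The complement of $\Sigma^m(P_n)$ is a finite union of great subspheres, each defined by equations of the form $\chi_S=0$. Every character in this complement has support of size at most $6m^2+3m$.
\end{main:spheres}

So membership in $\Sigma^m(P_n)$ depends only on which Dehn twists a character kills, and for fixed $m$ one finite list of subspheres serves for all $n$, up to relabeling. For $m=1$ the list is given by \cite{KMM15}: it consists of the characters supported on four points. We find the list for $m=2$, and so classify the finitely presented coabelian subgroups of $P_n$.

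\begin{main:two}
A class $[\chi]$ lies outside $\Sigma^2(P_n)$ if and only if $\chi$ kills the center and, after relabeling $\Omega$, is of one of the following types.
\begin{enumerate}
\item[(I)] The support of $\chi$ has at most five points.
\item[(II)] $\chi$ is a sum of two characters, each supported on at most four points.
\item[(III)] $\chi$ is supported on $\{1,\dots,6\}$, $\chi_{56}=0$, and $\chi_{ij5}=0$ for $1\le i<j\le4$.
\item[(IV)] $\chi$ is supported on $\{1,\dots,6\}$, $\chi_{12}=\chi_{34}=\chi_{56}=0$, and $\chi_{ijk}=0$ for all $i\in\{1,2\}$, $j\in\{3,4\}$, $k\in\{5,6\}$.
\end{enumerate}
\end{main:two}

The conjecture of Ershov and Zaremsky follows, as does a stronger form of Zaremsky's separation theorem; see Corollary~\ref{cor:dense}.

That acyclicity of $\CC_\chi$ is sufficient for the homological invariant comes from a standard criterion. For necessity we realize $\CC_\chi$, up to homotopy, as a lifted generic fiber of the function $\prod(z_i-z_j)^{\chi_{ij}}$ on moduli space. Its homology is then an infinite direct sum of contributions from atypical fibers. Using such a sum to obstruct finiteness properties is an idea we take from Dimca, Papadima and Suciu \cite{DPS09}. Morse theory for these functions on arrangement complements goes back to Orlik and Terao \cite{OT95} and Kohno and Pajitnov \cite{KP11}. Proposition~\ref{prop:weights} is in the spirit of the non-resonance conditions of Cohen, Dimca and Orlik \cite{CDO03}.

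Section~\ref{sec:invs} collects what we need about the invariants, and Section~\ref{sec:morse} develops the Morse theory. The groups are treated in Section~\ref{sec:gps} and the curve complex in Section~\ref{sec:cpx}. The theorems are proved in Section~\ref{sec:results}.

\section{BNSR-invariants}\label{sec:invs}

Let $G$ act freely and cocompactly on a contractible complex $Y$. Given a non-trivial character $\chi\colon G\to\R$, choose a continuous $h\colon Y\to\R$ with $h(gy)=h(y)+\chi(g)$. The class $[\chi]$ of $\chi$ under positive scaling lies in $\Sigma^m(G)$ if for each $t$ there is $s\le t$ such that $h^{-1}[t,\infty)\to h^{-1}[s,\infty)$ is trivial on $\pi_k$ for all $k<m$. Reduced integral homology in place of homotopy defines $\Sigma^m(G;\Z)$. We call $\chi$ \emph{integral} if $\chi(G)\subseteq\Z$. In the following statements $G$ and the cell stabilizers are of type $\F$.

\begin{cit}\cite{BNS87,BR88,Ren88}\label{cit:basic}
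The sets $\Sigma^m(G)$ and $\Sigma^m(G;\Z)$ are open and invariant under automorphisms. We have $\Sigma^1(G)=\Sigma^1(G;\Z)$, and $\Sigma^m(G)=\Sigma^2(G)\cap\Sigma^m(G;\Z)$ for $m\ge2$. A coabelian subgroup is of type $\F_m$ (respectively $\FP_m$) if and only if every non-trivial character vanishing on it lies in $\Sigma^m(G)$ (respectively $\Sigma^m(G;\Z)$).
\end{cit}

\begin{cit}\cite[Lemma~2.1]{MMV01}\label{cit:center}
If $\chi(Z(G))\ne0$, then $[\chi]\in\Sigma^m(G)$ for all $m$.
\end{cit}

The next criterion is due to Meinert and Schmitt.

\begin{cit}\cite[Theorem~3.2]{MMV98}\label{cit:action}
Let $X$ be a cocompact $G$-CW-complex. Suppose that for each $p$-cell $\sigma$ with $p\le m$, the restriction of $\chi$ to the stabilizer $G_\sigma$ is non-trivial and lies in $\Sigma^{m-p}(G_\sigma)$. If $X$ is $(m-1)$-connected, then $[\chi]\in\Sigma^m(G)$. If $X$ is $(m-1)$-acyclic, then $[\chi]\in\Sigma^m(G;\Z)$.
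\end{cit}

\begin{cit}[See the proof of {\cite[Proposition~3.1]{EZ25}}]\label{cit:euler}
If $G$ has a finite $d$-dimensional classifying space with non-zero Euler characteristic, then no non-trivial integral character of $G$ has kernel of type $\FP_d$.
\end{cit}

For an integral character $\chi$, call a $\Z G$-module $V$ \emph{$\chi$-graded} if $V=\bigoplus_{j\in\Z}V_j$ as an abelian group, with $gV_j=V_{j+\chi(g)}$ for all $g$ and $j$. The following lemma will produce whole subspheres outside the invariants. The gradings in it need not be compatible with each other.

\begin{lemma}\label{lem:graded}
Suppose $V\neq0$ is $\chi_i$-graded for $i=1,\dots,r$, and let $\psi\ne0$ be an integer combination of the $\chi_i$. Then $V$ is not finitely generated over $\Z[\ker\psi]$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Z[t^{\pm1}]$. For an integral character $\eta$, let $V^\eta$ be $V\otimes\Lambda$ with the action $g(v\otimes\lambda)=gv\otimes t^{\eta(g)}\lambda$. A $\Lambda G$-isomorphism $V^0\to V^\eta$ is a $\Lambda$-linear automorphism $A$ of $V\otimes\Lambda$ such that $A(g\otimes1)=(g\otimes t^{\eta(g)})A$ for all $g$. Composing and inverting such automorphisms shows that the $\eta$ admitting one form a group. This group contains each $\chi_i$: let $A$ multiply $V_j\otimes\Lambda$ by $t^j$. Hence $V^\psi\cong V^0$.

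As a $\Z G$-module $V^0$ is an infinite direct sum of copies of $V$, so it is not finitely generated. But if $v_1,\dots,v_s$ generated $V$ over $\Z[\ker\psi]$, and $\psi(G)=e\Z$ with $e>0$, then the elements $v_i\otimes t^j$ with $0\le j<e$ would generate $V^\psi$ over $\Z G$.
\end{proof}

\section{Morse theory}\label{sec:morse}

Let $X$ be a smooth connected complex projective variety of dimension $d$, let $D=\bigcup D_\alpha$ be a simple normal crossing divisor, and let $U=X\setminus D$. The real oriented blow-up $\widehat U$ of $X$ along $D$ is a compact manifold with corners. It has interior $U$, and one face $\partial_\alpha$ over each $D_\alpha$.

We consider functions $\rho=\sum b_k\log|u_k|$, where the $b_k$ are real and the $u_k$ are nowhere vanishing regular functions on $U$. The \emph{order} of $\rho$ along $D_\alpha$ is $\rho_\alpha=\sum b_k\operatorname{ord}_{D_\alpha}(u_k)$. Put
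\[
\partial_\rho=\bigcup_{\rho_\alpha>0}\partial_\alpha,\qquad U_R=\{x\in U\mid\rho(x)<-R\}.
\]

\begin{lemma}\label{lem:tube}
Suppose $U_{R'}\to U_R$ is a homotopy equivalence whenever $R'\ge R$ are sufficiently large. Then for large $R$ the subspaces $U_R$ and $\partial_\rho$ of $\widehat U$ are joined by a zigzag of inclusions that are weak homotopy equivalences.
\end{lemma}

\begin{proof}
Choose compatible collars of the faces. They give functions $x_\alpha\colon\widehat U\to[0,\infty]$, equal to minus the logarithm of the collar coordinate on the collar of $\partial_\alpha$ and to $0$ elsewhere. On $U$ each $x_\alpha$ can be rescaled without changing the others. Put $\ell=-\sum\rho_\alpha x_\alpha$. A collar coordinate is comparable to the absolute value of a local equation of $D_\alpha$, so $|\rho-\ell|<C$ on $U$ for some constant $C$.

Let $Q$ be the union of the open collars $\{x_\alpha>0\}$ with $\rho_\alpha>0$. The inclusions $\partial_\rho\subseteq Q\supseteq Q\cap U$ are homotopy equivalences. For $R>0$ the set $U'_R=\{\ell<-R\}$ lies in $Q\cap U$. Any compact subset of $Q\cap U$ can be pushed into $U'_R$ by shrinking the $x_\alpha$ with $\rho_\alpha\le0$ to zero and multiplying the others by a large constant. This deformation preserves both $Q\cap U$ and $U'_R$, so $U'_R\subseteq Q\cap U$ is a weak equivalence. Finally, in the chain
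\[
U'_{R+3C}\subseteq U_{R+2C}\subseteq U'_{R+C}\subseteq U_R
\]
both composites of two consecutive inclusions are weak equivalences. Hence so are all three inclusions.
\end{proof}

\begin{lemma}\label{lem:morse}
If $U$ is affine and $\rho_\alpha\ne0$ for all $\alpha$, then the pair $(\widehat U,\partial_\rho)$ is $(d-1)$-connected.
\end{lemma}

\begin{proof}
A Hermitian metric on the logarithmic tangent bundle of $(X,D)$ gives a complete metric on $U$. The form $\sum b_k\,du_k/u_k$ is a holomorphic section of $\Omega^1_X(\log D)$ with real part $d\rho$. Its residues are the $\rho_\alpha$, so it has no zero on $D$. Thus $|d\rho|$ is bounded away from zero outside a compact subset of $U$. The critical set of $\rho$ is therefore a compact analytic subset of an affine variety, and so is finite.

Near each critical point $\rho$ is the real part of a holomorphic function. Adding the real part of a small generic complex linear function, cut off away from the point, makes $\rho$ a Morse function all of whose critical points have index $d$. By completeness and the bound on $|d\rho|$, the usual gradient flow arguments apply. They show that the hypothesis of Lemma~\ref{lem:tube} holds, and that up to homotopy $U$ is obtained from $U_R$, for large $R$, by attaching $d$-cells.
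\end{proof}

Now let $\Phi\colon U\to\C^*$ be a regular function such that $\chi=\Phi_*\colon\pi_1(U)\to\Z$ is onto, and take $\rho=\log|\Phi|$. By \cite[Corollaire~5.1]{Ver76} there is a finite set $B\subset\C^*$ outside which $\Phi$ is a locally trivial fibration. Take $R$ so large that the punctured disk $\mathbb D=\{0<|z|<e^{-R}\}$ misses $B$. In particular Lemma~\ref{lem:tube} applies. Let $\widetilde U$ be the universal cover, and $\widetilde U_R$ the full preimage of $U_R$.

\begin{lemma}\label{lem:strips}
Each module $H_k(\widetilde U,\widetilde U_R)$ is $\chi$-graded. If these modules vanish for $k\le2$, then no fiber of $\Phi$ has more than one irreducible component.
\end{lemma}

\begin{proof}
Lift $\log\Phi$ to $f\colon\widetilde U\to\C$, so that $f(gx)=f(x)+2\pi i\chi(g)$. This is a fibration away from $\exp^{-1}(B)$. Choose $\theta$ such that the union $L$ of the lines $\operatorname{Im}z\in\theta+2\pi\Z$ misses $\exp^{-1}(B)$. Let $O$ be the union of the half plane $\operatorname{Re}z<-R$ with a thin open $2\pi i$-periodic neighborhood of $L$. Then $f$ is a fibration over the contractible set $O$, so $\widetilde U_R\subseteq f^{-1}(O)$ is a homotopy equivalence. Excising $f^{-1}(L)$ gives
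\[
H_k(\widetilde U,\widetilde U_R)\cong\bigoplus_{j\in\Z}H_k\bigl(f^{-1}(O_j),f^{-1}(O_j\cap O)\bigr),
\]
where the $O_j$ are the successive strips of $\C\setminus L$. An element $g$ shifts the summands by $\chi(g)$. This is the grading.

Suppose the modules vanish for $k\le2$. Then $H_2(U,U_R)=0$, and $\widetilde U_R$ is connected. The quotient $\widetilde U_R/\ker\chi$ is the product of a half plane with the generic fiber of $\Phi$, so that fiber is connected. Enlarge $B$ to contain any given value $b$, increasing $R$ if needed, and put $U^\circ=U\setminus\Phi^{-1}(B)$. The sequence of the triple gives an injection
\[
H_2(U,U^\circ)\longrightarrow H_1(U^\circ,U_R)\cong H_1(\C^*\setminus B,\mathbb D)\cong\Z^B,
\]
where the first isomorphism uses connectedness of the fiber. The group on the left is free on small disks transverse to the irreducible components of $\Phi^{-1}(B)$. All components over $b$ map to multiples of the same basis vector, so there is at most one.
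\end{proof}

\section{Pure braid groups and their characters}\label{sec:gps}

Let $\Omega$ be a finite set with $N=|\Omega|\ge3$. Let $M_\Omega$ be the space of tuples $(z_i)_{i\in\Omega}$ of distinct points of $\mathbb P^1$, modulo M\"obius transformations, and let $G_\Omega=\pi_1(M_\Omega)$. This is the pure mapping class group of the sphere with punctures $\Omega$. For $\Omega=\{1,\dots,n,\infty\}$ we have $P_n\cong G_\Omega\times\Z$, the second factor being the center \cite[Chapter~9]{FM12}. If $G_\Omega$ acts on $Y$ as in Section~\ref{sec:invs}, then $P_n$ acts on $Y\times\R$. Hence a character killing the center lies in a given invariant of $P_n$ exactly when it lies in that of $G_\Omega$. By Citation~\ref{cit:center} it is therefore enough to study $G=G_\Omega$, with $N\ge4$.

The variety $M_\Omega$ is affine, and is an iterated bundle of $N-3$ punctured spheres. It is homotopy equivalent to a finite aspherical complex of dimension $N-3$, with Euler characteristic $\pm(N-3)!$. For $\Omega'\subseteq\Omega$ with $|\Omega'|\ge3$, forgetting points gives an epimorphism $G_\Omega\to G_{\Omega'}$ whose kernel is of type $\F$.

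As in the introduction, the characters of $G$ are the symmetric real matrices $(\chi_{ij})_{i,j\in\Omega}$ with zero diagonal and zero row sums. Pulling back along a forgetful map extends a matrix by zeros. The row sums give $\chi_S=\chi_{\Omega\setminus S}$ for every $S$. A \emph{split} is a partition of $\Omega$ into two parts of size at least two, and we name it by either part. A split $S$ is \emph{living}, \emph{dead} or \emph{positive} if $\chi_S\ne0$, $\chi_S=0$ or $\chi_S>0$, respectively. Put
\[
L(\chi)=\{\psi\mid\psi_S=0\text{ for every split $S$ that is dead for $\chi$}\}.
\]

Since the row sums vanish, $\rho_\chi=\sum_{\{i,j\}}\chi_{ij}\log|z_i-z_j|$ is a well defined function on $M_\Omega$. If $\chi$ is integral, then $\rho_\chi=\log|\Phi|$ for the regular function $\Phi=\prod(z_i-z_j)^{\chi_{ij}}$, and $\Phi_*=\chi$.

Complex conjugation induces an automorphism of $G$ that negates every character. So, as observed in \cite{Zar17}, the invariants are symmetric. By Citation~\ref{cit:basic}, a non-trivial integral $\chi$ thus satisfies
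\begin{equation}\label{eq:kernel}
[\chi]\in\Sigma^m(G;\Z)\iff\ker\chi\text{ is of type }\FP_m.
\end{equation}
With Citation~\ref{cit:euler} and openness, this recovers the fact that
\begin{equation}\label{eq:top}
\Sigma^{N-3}(G;\Z)=\emptyset.
\end{equation}

\section{The complex}\label{sec:cpx}

The curve complex has a vertex for each isotopy class of essential simple closed curves on the punctured sphere, and a simplex for each finite family of such classes with disjoint representatives. Each curve induces a split, its \emph{type}. For a set $\A$ of splits, let $\CC_\A$ be the full subcomplex on the curves with type in $\A$. Thus $\CC_\chi=\CC_\A$ when $\A$ is the set of positive splits. It is non-empty for $\chi\neq0$, since some $\chi_{ij}$ is then positive.

The group $G$ acts cocompactly on $\CC_\A$. The stabilizer $G_\sigma$ of a simplex is of type $\F$. It fixes each curve of $\sigma$, since these have different types, and the Dehn twists about these curves are central in $G_\sigma$. Citations~\ref{cit:center} and~\ref{cit:action} now give the following.

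\begin{lemma}\label{lem:living}
Let $m\ge1$, and let $\A$ consist of splits that are living for $\chi$. If $\CC_\A$ is $(m-1)$-connected, then $[\chi]\in\Sigma^m(G)$. If it is $(m-1)$-acyclic, then $[\chi]\in\Sigma^m(G;\Z)$. \qed
\end{lemma}

\begin{cit}\cite{Knu83,Har81,Loo95,Iva02}\label{cit:harvey}
The moduli space $\overline M_\Omega$ of stable curves is smooth and projective. The complement of $M_\Omega$ is a simple normal crossing divisor with one component $D_S$ for each split $S$. The universal cover of the real oriented blow-up $\widehat M_\Omega$ is the bordification of Teichm\"uller space, and is contractible. The components of the preimage of $\partial_S$ correspond equivariantly to the curves of type $S$. A family of components, of any types, has a common point exactly when the curves span a simplex, and the intersection is then contractible.
\end{cit}

By the Nerve Lemma, the preimage of $\partial_\A=\bigcup_{S\in\A}\partial_S$ in the universal cover is homotopy equivalent to $\CC_\A$, compatibly with the action of $G$ on homology. Along $D_S$ the points of $S$ collide at a common rate, so $\rho_\chi$ has order $\chi_S$ there. Hence, if $\chi\colon G\to\Z$ is onto and $U=M_\Omega$, Lemma~\ref{lem:tube} gives isomorphisms of $\Z G$-modules
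\begin{equation}\label{eq:bridge}
\widetilde H_k(\CC_\chi)\cong H_{k+1}(\widetilde U,\widetilde U_R).
\end{equation}

We also need a finite test for the homotopical invariants. Given a partition $\Omega=I\sqcup J$ with $|J|\ge3$, call $S\subseteq\Omega$ an \emph{$I$-set} if $|S|\ge2$ and $|S\cap J|\le1$. Distinct $I$-sets name distinct splits.

\begin{proposition}\label{prop:weights}
Suppose $[\chi]\notin\Sigma^m(G)$, where $m\ge1$, and let $|I|=m+1$ and $|J|\ge3$. Then there are weights $w_S\ge0$, vanishing unless $S$ is a dead $I$-set, and numbers $c_x\ge0$ for $x\in\Omega$, vanishing on $J$ but not on all of $I$, such that
\begin{equation}\label{eq:weights}
\sum_{S\supseteq\{x,y\}}w_S=c_x+c_y\qquad\text{for all }x\neq y.
\end{equation}
\end{proposition}

\begin{proof}
We first show that no character $\psi$ is negative on all the $I$-sets that are dead for $\chi$. Suppose $\psi$ is such a character. After a perturbation it is non-zero on every split. Let $\A$ be the set of $I$-sets with $\psi_S>0$; these are all living for $\chi$.

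Consider the forgetful map $\overline M_\Omega\to\overline M_J$. The divisors $D_S$ that meet the preimage of $M_J$ are exactly those named by $I$-sets. Each open stratum over $M_J$ is a product of moduli spaces, and it maps to $M_J$ by forgetting points in one factor, hence submersively. By Ehresmann's theorem, the part of the pair $(\widehat M_\Omega,\partial_\A)$ over $M_J$ is a bundle of pairs. Its fiber is $(\widehat U,\partial_\rho)$, where $U$ is the configuration space of $m+1$ points in a sphere with punctures $J$, and $\rho=\rho_\psi|_U$. This $U$ is affine of dimension $m+1$, so the fiber pair is $m$-connected by Lemma~\ref{lem:morse}. The total pair is then $m$-connected as well. Restoring the faces over the boundary of $\overline M_J$ does not change its homotopy type. Thus $\CC_\A$ is $(m-1)$-connected, and Lemma~\ref{lem:living} gives $[\chi]\in\Sigma^m(G)$, a contradiction.

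By Gordan's theorem of the alternative, there are weights $w_S\ge0$ on the dead $I$-sets, not all zero, with $\sum w_S\psi_S=0$ for every character $\psi$. As a linear form in the entries $\psi_{xy}$, this sum is a combination of the row sums, which is~\eqref{eq:weights} for some real $c_x$. For $x,y\in J$ the left side of~\eqref{eq:weights} is zero, so $c$ vanishes on $J$ because $|J|\ge3$. Taking $x\in I$ and $y\in J$ gives $c_x\ge0$. Finally $c\ne0$, since $w\ne0$.
\end{proof}

\section{Main results}\label{sec:results}

\subsection{The homological invariants}

\begin{proposition}\label{prop:hom}
Let $\chi\ne0$ and $m\ge1$. If $\CC_\chi$ is $(m-1)$-acyclic, then $[\chi]\in\Sigma^m(G;\Z)$. If it is not, then $[\psi]\notin\Sigma^m(G;\Z)$ for every non-zero $\psi\in L(\chi)$, and in particular for $\psi=\chi$.
\end{proposition}

\begin{proof}
The first statement is a case of Lemma~\ref{lem:living}. For the second, let $k$ be least with $V=\widetilde H_k(\CC_\chi)\ne0$, so that $0\le k<m$. The characters with the same sign as $\chi$ on every split form a non-empty open cone in the rational subspace $L(\chi)$. Choose epimorphisms $\chi_1,\dots,\chi_r\colon G\to\Z$ in this cone that span $L(\chi)$. Then $\CC_{\chi_i}=\CC_\chi$, so $V$ is $\chi_i$-graded for every $i$, by~\eqref{eq:bridge} and Lemma~\ref{lem:strips}.

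Let $\psi$ be an integer combination of the $\chi_i$ that is non-zero on every split living for $\chi$, and let $H=\ker\psi$. For each simplex $\sigma$ of $\CC_\chi$, the character $\psi$ is non-trivial on the center of $G_\sigma$. Hence $HG_\sigma$ has finite index in $G$, and $H\cap G_\sigma$ is of type $\FP_\infty$ by Citations~\ref{cit:basic} and~\ref{cit:center}. So the simplicial chain modules $C_q$ of $\CC_\chi$ are of type $\FP_\infty$ over $\Z H$. By the choice of $k$, the module $Z_k$ of reduced $k$-cycles fits into an exact sequence
\[
0\to Z_k\to C_k\to\dots\to C_0\to\Z\to0.
\]
If $H$ were of type $\FP_m$, then $Z_k$ would be of type $\FP_{m-k-1}$ over $\Z H$ by dimension shifting \cite[Proposition~1.4]{Bie81}. Its quotient $V$ would be finitely generated over $\Z H$, contrary to Lemma~\ref{lem:graded}. By~\eqref{eq:kernel}, $[\psi]\notin\Sigma^m(G;\Z)$. Such classes $[\psi]$ are dense in the sphere of $L(\chi)$, and the complement of $\Sigma^m(G;\Z)$ is closed.
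\end{proof}

\begin{corollary}\label{cor:support}
If $\chi\neq0$ is supported on $\Omega'\subseteq\Omega$, then $[\chi]\in\Sigma^m(G_\Omega;\Z)$ if and only if $[\chi]\in\Sigma^m(G_{\Omega'};\Z)$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:hom} we may replace $\chi$ by an integral character with the same signs on all splits. Its kernel in $G_\Omega$ maps onto its kernel in $G_{\Omega'}$, and this map has kernel of type $\F$. So one is of type $\FP_m$ exactly when the other is \cite[Proposition~2.7]{Bie81}. Now use~\eqref{eq:kernel}.
\end{proof}

\subsection{The second invariant}

To pass to the homotopical invariants we compute $\Sigma^2(G)$ outright. Types (I)--(IV) are as in the introduction.

\begin{lemma}\label{lem:types}
No character of type (I), (II), (III) or (IV) lies in $\Sigma^2(G;\Z)$.
\end{lemma}

\begin{proof}
Type (I) follows from Corollary~\ref{cor:support} and~\eqref{eq:top}.

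For type (II), let the summands be supported on four-point sets $A$ and $A'$. We may assume $|A\cap A'|\le2$, as otherwise we are in type (I). Choose disjoint triples $T\subset A$ and $T'\subset A'$ with $|T\cap A'|\le1$ and $|T'\cap A|\le1$, and disjoint disks enclosing exactly $T$ and $T'$. The mapping classes supported in the first disk map onto $G_A\cong F_2$ and trivially to $G_{A'}$, and symmetrically for the second disk. Since $F_2$ is free, the map $G\to G_A\times G_{A'}$ is a split epimorphism. So the kernel of an integral character pulled back from $F_2\times F_2$ retracts onto the corresponding kernel in $F_2\times F_2$. The latter is not of type $\FP_2$, by Citation~\ref{cit:euler}, so neither is the former. The case follows from~\eqref{eq:kernel} and openness.

For the other two types we may assume $\Omega=\{1,\dots,6\}$. By Proposition~\ref{prop:hom}, it suffices in each case to find one $\chi$ whose dead splits are exactly those in the definition, and for which $\CC_\chi$ is not $1$-acyclic.

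For type (III), put $(b_1,\dots,b_4)=(-3,1,1,1)$, and let $\chi_{56}=0$, $\chi_{i5}=\chi_{i6}=b_i$ and $\chi_{ij}=-b_i-b_j$ for $1\le i<j\le4$. The dead splits are as required. The positive splits are $i5$, $i6$, $i56$ and $1i$, for $i\in\{2,3,4\}$. Send each curve of type $i5$, $i6$ or $i56$ to $i$, and each curve of type $1i$ to a fixed element of $\{2,3,4\}\setminus\{i\}$.

A curve of type $1i$ crosses all curves of types $i5$, $i6$, $i56$, and $1j$ with $j\neq i$. So the image of a simplex containing it misses $i$. In any other simplex, two curves with different images have types $i5$ and $j6$, so there are at most two images. We have therefore defined a simplicial map from $\CC_\chi$ to the boundary of the triangle with vertices $2,3,4$. Now place $5$ and $6$ at the poles and the other punctures on the equator. The curves around the meridian arcs $25,36,45,26,35,46$ form a loop in $\CC_\chi$, which winds twice around the triangle. Hence $H_1(\CC_\chi)\ne0$.

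For type (IV), let $q_k$ be a binary quadratic form with roots $z_{2k-1}$ and $z_{2k}$, for $k=1,2,3$. For each cyclic permutation $(k,l,l')$ of $(1,2,3)$ put
\[
\phi_k=\frac{q_l(z_{2k-1})\,q_{l'}(z_{2k})}{q_{l'}(z_{2k-1})\,q_l(z_{2k})}\colon M_\Omega\to\C^*.
\]
Let $\Phi=\phi_1\phi_2^2\phi_3^3$ and $\chi=\Phi_*$. Reading off exponents, $\chi$ vanishes on the splits in the definition of type (IV). On the other pairs it takes the values $\pm k\pm l$ with $k\ne l$, and on the other triples the values $\pm2k$. So its dead splits are as required. It takes the value $1$, so it maps onto $\Z$.

We have $\phi_k=1$ exactly when a non-trivial combination of $q_l$ and $q_{l'}$ vanishes at both roots of $q_k$, that is, when $q_1,q_2,q_3$ are linearly dependent. This condition defines a hypersurface $Z\subset M_\Omega$, which contains $(1,-1,2,-2,3,-3)$ and on which $\Phi=1$. At the point $(0,\infty,1,-1,i,-i)$ all three $\phi_k$ equal $-1$. This point lies in $\Phi^{-1}(1)$ but not in $Z$, so the fiber $\Phi^{-1}(1)$ is reducible. By Lemma~\ref{lem:strips} and~\eqref{eq:bridge}, $\CC_\chi$ is not $1$-acyclic.
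\end{proof}

For the converse, view the support of $\chi$ as a graph, with an edge $xy$ whenever $\chi_{xy}\ne0$. Each vertex has degree at least two. A character supported on three points is zero. A character supported on $\{u,v,p,q\}$ has $\chi_{uv}=\chi_{pq}$, $\chi_{up}=\chi_{vq}$ and $\chi_{uq}=\chi_{vp}$, and it vanishes on every triple in that set.

Call two points $u,v$ of the support \emph{twins} if some character supported on a set $\{u,v,p,q\}$ has the same rows $u$ and $v$ as $\chi$. Then $p$ and $q$ are exactly the other points adjacent to $u$ or $v$, and $\chi_{uvp}=\chi_{uvq}=0$. We call them the \emph{anchors}. Non-adjacent twins have opposite rows.

\begin{lemma}\label{lem:test}
Suppose $[\chi]\notin\Sigma^2(G)$ and the support of $\chi$ has at least six points. Then the following holds.
\begin{enumerate}
\item[$(*)$] If $x,y,u,v$ are distinct points of the support, $xy$ is an edge, and $u,v$ are not twins, then one of $\chi_{xyu}$, $\chi_{xyv}$, $\chi_{xyuv}$ is zero.
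\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:weights} with $I=\{x,u,v\}$. If $c_x>0$, then some dead $I$-set contains $x$ and $y$, which is the claim.

Suppose $c_x=0$; we show that $u,v$ are twins. By~\eqref{eq:weights}, a set of positive weight has at most one point outside $\{u,v\}$. So for $j\notin\{u,v\}$ we have
\[
w_{uj}+w_{uvj}=c_u,\qquad w_{vj}+w_{uvj}=c_v,\qquad\text{and}\qquad\sum_jw_{uvj}\le c_u+c_v.
\]
Say $c_u\ge c_v$. The point $u$ has a neighbor $j\ne v$, and $w_{uj}=0$ gives $c_u=w_{uvj}\le c_v$. So we may scale to get $c_u=c_v=1$. Every $j\notin\{u,v\}$ adjacent to $u$ or $v$ then has $w_{uvj}=1$. Hence $\chi_{uvj}=0$ for such $j$, and there are at most two of them. If there were only one, the row sums would give $\chi_{uj}=\chi_{vj}=-\chi_{uv}$, and $\chi_{uvj}=0$ would make all three zero. So there are two, say $p$ and $q$. The row sums now give $\chi_{uq}=\chi_{vp}$ and $\chi_{vq}=\chi_{up}$, so $u,v$ are twins.
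\end{proof}

In the next two lemmas we discard the points outside the support. So $\Omega$ is the support of $\chi$, $N\ge6$, and $(*)$ holds. We are free to multiply $\chi$ by any non-zero real number.

\begin{lemma}\label{lem:twins}
If there are twins, then $\chi$ is of type (II).
\end{lemma}

\begin{proof}
Let $1,2$ be twins with anchors $3,4$, and let $\chi'$ be the corresponding four-point character. If $N=6$, then $\chi-\chi'$ is supported on four points and we are done. So assume that $W=\Omega\setminus\{1,2,3,4\}$ has at least three points. None of them is adjacent to $1$ or $2$.

\emph{Case 1: the twins can be chosen adjacent.} Normalize $\chi_{12}=1$. Applying $(*)$ to the edge $12$ shows that any $u,v\in W$ are twins or have $\chi_{uv}=-1$. No $w\in W$ is a twin of $1$, since $2$ would be an anchor while $\chi_{12w}=1$. Applying $(*)$ to an edge $xy$ in $W$ and the pair $1,w$ therefore gives $\chi_{xyw}=0$. Thus $\chi$ vanishes on all triples in $W$.

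Three points of $W$ cannot be pairwise non-adjacent, for their rows would be pairwise opposite. So there are $u,v\in W$ with $\chi_{uv}>0$. They are twins; let $\chi''$ be their four-point character. Every other $w\in W$ has $\chi_{uw}+\chi_{vw}\neq0$ and is an anchor, so $|W|\le4$. If $|W|=3$, then $\chi-\chi'-\chi''$ is supported on the three points outside $\{1,2,u,v\}$, and so is zero. If $W=\{u,v,u',v'\}$, then vanishing on triples gives $\chi_{u'v'}=\chi_{uv}>0$. So $u',v'$ are twins with anchors $u,v$. No edge leaves $W$, and $\chi$ is the sum of its restrictions to $W$ and to $\{1,2,3,4\}$.

\emph{Case 2: no twins are adjacent.} Normalize $\chi_{13}=1$, so $\chi_{23}=-1$. Applying $(*)$ to the edges $13$ and $23$ shows that
\begin{equation}\label{eq:signs}
\{1,-1\}\subseteq\{\chi_{3u},\chi_{3v},\chi_{3uv}\}\quad\text{whenever $u,v\in W$ are not twins.}
\end{equation}
Suppose $uv$ is an edge in $W$. Applying $(*)$ to this edge and the pair $1,3$ gives $\chi_{3uv}\in\{0,-1\}$, and the pair $2,3$ gives $\chi_{3uv}\in\{0,1\}$. So $\chi_{3uv}=0$. Then~\eqref{eq:signs} gives $\chi_{3u}+\chi_{3v}=0$, and hence $\chi_{uv}=0$, a contradiction. So $W$ contains no edge, and each of its points is adjacent to $3$ and $4$. Some two points $u,v\in W$ have $\chi_{3u}$ and $\chi_{3v}$ of the same sign. They are not twins, and they violate~\eqref{eq:signs}. So this case does not occur.
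\end{proof}

\begin{lemma}\label{lem:notwins}
If there are no twins, then $N=6$ and $\chi$ is of type (III) or (IV).
\end{lemma}

\begin{proof}
For any $x\neq y$ the row sums give
\begin{equation}\label{eq:sum}
\sum_{u\ne x,y}\chi_{xyu}=(N-4)\chi_{xy}.
\end{equation}
Fix an edge $xy$, normalize $\chi_{xy}=1$, and write $\delta_u=\chi_{xyu}$. Let $A$ be the set of $u\ne x,y$ with $\delta_u\ne0$, let $E$ be the set of those with $\delta_u=0$, and put $r=|A|\ge1$. For $u,v\in A$, condition $(*)$ says that $\chi_{uv}=1-\delta_u-\delta_v$. Summing, and using~\eqref{eq:sum},
\begin{equation}\label{eq:E}
\begin{split}
\chi_E=\chi_{A\cup\{x,y\}}&=1+(N-4-r)+\binom r2-(r-1)(N-4)\\
&=-\tfrac12(r-2)(2N-7-r).
\end{split}
\end{equation}
If $|E|\le1$, the left side is zero, while $3\le r\le N-2$ makes the right side negative. Hence $r\le N-4$ for every edge.

\emph{Suppose $N\ge7$.} Choose $xy$ with $|\chi_{xy}|$ maximal. Then $\delta_u+\delta_v\le2$ for distinct $u,v\in A$. If $r\ge2$, averaging and~\eqref{eq:sum} give $N-4\le r$. So $r=N-4$ and $|E|=2$, and~\eqref{eq:E} gives $\chi_E\le-2$, contrary to maximality. Thus $A=\{u\}$ and $N-4=\delta_u\le3$. This forces $N=7$ and $\chi_{xu}=\chi_{yu}=1$.

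The edges $xu$ and $yu$ are now maximal too, so each lies in only one living triple, namely $xyu$. It follows that $\chi_{xv}=\chi_{yv}=\chi_{uv}=-\frac12$ for all four points $v\in E$. Passing to complements, $\chi_E=3$, and $\chi$ equals $\frac32$ on each triple in $E$. An edge in $E$, together with the other two points of $E$, violates $(*)$.

\emph{So $N=6$.} Every edge lies in at most two living triples. The values of $\chi$ on the ten splits into triples sum to zero, and by~\eqref{eq:sum} they are not all zero. Choose such a split $X\sqcup Y$ with $|\chi_X|$ maximal, and normalize $\chi_X=1$. Arrange the other nine values in the matrix
\[
t_{xy}=\chi_{(X\setminus\{x\})\cup\{y\}}=\chi_{(Y\setminus\{y\})\cup\{x\}}\qquad(x\in X,\ y\in Y).
\]
The entries lie in $[-1,1]$ and sum to $-1$. Call row $x$ dead or living according as the pair $X\setminus\{x\}$ is, and likewise for columns. We have three facts.
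\begin{itemize}
\item A dead row or column sums to $-1$, by~\eqref{eq:sum}.
\item A living row or column has at most one non-zero entry, since an edge lies in at most two living triples.
\item If row $x$ and column $y$ are both living, then $t_{xy}=0$. This is $(*)$ for the edge $X\setminus\{x\}$ and the pair $x,y$, since $\chi_{X\cup\{y\}}=\chi_{Y\setminus\{y\}}\neq0$.
\end{itemize}
Let there be $\alpha$ dead rows and $\beta$ dead columns, say with $\alpha\ge\beta$. The total sum shows that $\alpha\le2$, and that the entries lying in both a dead row and a dead column sum to $1-\alpha-\beta$.

If $\beta=0$, then $\alpha=1$, and all non-zero entries lie in the dead row $x$. So the pair $X\setminus\{x\}$ is dead, as is every split into triples that separates it. This is type (III).

If $\beta\ge1$, we claim that all non-zero entries lie in the union of one dead row and one dead column. For $(\alpha,\beta)=(1,1)$ this is the third fact. For $(2,1)$, both entries where the dead column meets a dead row equal $-1$. The other two entries of each dead row are then opposite. By the second fact they vanish in one of these rows, and the claim follows. For $(2,2)$, the living row sums to $1$, so its only non-zero entry is a $1$, in some dead column $y$. The other two entries of that column must be $-1$. Symmetrically, some dead row $x$ has a $1$ in the living column and $-1$ in both dead columns. The entries in dead rows and dead columns sum to $-3$, so the fourth of them is zero. This proves the claim.

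Let row $x$ and column $y$ be as in the claim, and consider the pairs $X\setminus\{x\}$, $Y\setminus\{y\}$ and $\{x,y\}$. The four splits into triples that separate all three pairs correspond to the entries outside this row and column, so they are dead. Each of the other six keeps exactly two pairs together. By~\eqref{eq:sum}, the values of $\chi$ on the three pairs therefore sum to zero. Two of the pairs are dead, hence so is the third. This is type (IV).
\end{proof}

\begin{theorem}\label{thrm:two}
The complements of $\Sigma^2(P_n)$ and $\Sigma^2(P_n;\Z)$ both consist of the classes of those non-trivial characters that kill the center and are of type (I), (II), (III) or (IV).
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:test}, \ref{lem:twins} and~\ref{lem:notwins}, a character outside $\Sigma^2(G)$ is of one of the four types. By Lemma~\ref{lem:types}, these types lie outside $\Sigma^2(G;\Z)$, which contains $\Sigma^2(G)$.
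\end{proof}

\subsection{All degrees}

\begin{theorem}\label{thrm:all}
For all $m\ge1$ we have $\Sigma^m(P_n)=\Sigma^m(P_n;\Z)$. If $\chi\ne0$ kills the center, then $[\chi]\in\Sigma^m(P_n)$ if and only if $\widetilde H_k(\CC_\chi;\Z)=0$ for all $k<m$.
\end{theorem}

\begin{proof}
The equality follows from Theorem~\ref{thrm:two} and Citation~\ref{cit:basic}. The criterion is then Proposition~\ref{prop:hom}.
\end{proof}

In particular, a coabelian subgroup of $P_n$ of type $\FP_m$ is of type $\F_m$.

\begin{theorem}\label{thrm:spheres}
The complement of $\Sigma^m(P_n)$ is a finite union of great subspheres, each defined by equations of the form $\chi_S=0$. Every character in this complement has support of size at most $6m^2+3m$.
\end{theorem}

\begin{proof}
Let $[\chi]\notin\Sigma^m(P_n)$. Then $\chi_{\{1,\dots,n\}}=0$. By Proposition~\ref{prop:hom} the whole sphere of $L(\chi)$ lies in the complement, and there are only finitely many subspaces $L(\chi)$.

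For the bound we may assume $N\ge m+4$. Let $I$ be any set of $m+1$ points of the support, and take $w$ and $c$ from Proposition~\ref{prop:weights}. Choose $i\in I$ with $c_i$ maximal, and let $e$ be its number of neighbors in $J$. For each such neighbor $j$, the sets containing $i$ and $j$ have total weight $c_i$. Each of them that has positive weight contains a second point of $I$. Thus
\[
e\,c_i\le\sum_{i'\in I\setminus\{i\}}(c_i+c_{i'})\le2mc_i,
\]
so $i$ has degree at most $3m$. Since $I$ was arbitrary, at most $m$ points have degree greater than $3m$.

If $I$ contains no edge, then for each $j\in J$ we have
\[
0=\sum_{S\ni j}w_S\chi_S=\sum_{i\in I}c_i\chi_{ij}.
\]
So a non-trivial non-negative combination of the rows indexed by $I$ vanishes. Among any $2m+1$ non-zero vectors, some $m+1$ lie in an open half space. Hence a subset of the support containing no edge has at most $2m$ points. The points of degree at most $3m$ can be properly colored with $3m+1$ colors, so the support has at most $m+2m(3m+1)$ points.
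\end{proof}

\begin{corollary}\label{cor:dense}
Suppose $\chi$ kills the center, its support has $k+4$ points, and no split of the support is dead. Then $[\chi]\in\Sigma^k(P_n)\setminus\Sigma^{k+1}(P_n)$. Moreover $\Sigma^{n-3}(P_n/Z(P_n))$ is dense in the character sphere.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:support} and Theorem~\ref{thrm:all}, we may assume that $\Omega$ is the support. The negative statement is then~\eqref{eq:top}. The positive one is trivial for $k=0$. For $k\ge1$ it follows from Proposition~\ref{prop:weights} with $|J|=3$, since there are no dead sets to carry weight. Taking $k=n-3$ shows that $\Sigma^{n-3}(G)$ contains the complement of the finitely many hyperplanes $\chi_S=0$.
\end{proof}

The characters $\chi^m_n$ used for the separation theorem in \cite{Zar17} satisfy this hypothesis with $k=m-3$.

\begin{remark}
The complexes $\CC_\chi$ are infinite, and we do not give an algorithm that decides their acyclicity. Explicit lists of the subspheres in Theorem~\ref{thrm:spheres} are now available for $m\le2$ and for $m\ge n-2$, which covers every $m$ when $n\le5$. We have no such list for $3\le m\le n-3$. The bound $6m^2+3m$ is not sharp for $m\le2$, where the optimal value is $4m$. It cannot be lowered below $4m$ in any degree: a sum of $m$ non-zero four-point characters with disjoint supports factors through a retraction onto $(F_2)^m$, and so lies outside $\Sigma^m(P_n)$. We do not know whether $4m$ always suffices.
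\end{remark}

\end{document}
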